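\documentclass{llncs}

\usepackage{amsmath}
\usepackage{amssymb}

\spnewtheorem{observation}{Observation}{\bfseries}{\itshape}
\newcommand{\F}{\mathbb{F}}
\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\DeclareMathOperator{\agr}{agr}
\DeclareMathOperator{\rdeg}{rdeg}
\DeclareMathOperator{\dev}{dev}
\DeclareMathOperator{\Tr}{Tr}

\title{Projection Games are NP-Hard to Approximate Within $2^{\Omega(\sqrt{\log n})}$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\institute{}

\begin{document}
\maketitle

\begin{abstract}
The projection games problem (\textsc{Label Cover}) is the usual source of inapproximability results, and its hardness determines how strong those results are. The best polynomial-time algorithms for it lose a polynomial factor, yet NP-hardness has been known only for polylogarithmic factors. We prove the following.
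\begin{enumerate}
\item It is NP-hard to tell a satisfiable projection game of size $N$ from one of value $2^{-\Omega(\sqrt{\log N})}$.
\item For every $\varepsilon$, \textsc{Sat} reduces to projection games with error $\varepsilon$ and size $n^{O(1+\log(1/\varepsilon)/\sqrt{\log n})}$. Parallel repetition of the basic PCP theorem gives size $n^{O(\log(1/\varepsilon))}$.
\end{enumerate}
The main ingredient is an expanding geometry of points, lines and planes over $\F_q$. Functions of degree only $O(\log q)$ on each of its lines form a space of dimension polynomial in the number of points.
\end{abstract}

\section{Introduction}

We study the approximability of projection games, or \textsc{Label Cover}.

\textsc{Input:} A bipartite graph $(A,B,E)$, alphabets $\Sigma_A$ and $\Sigma_B$, and a map $\pi_e:\Sigma_A\to\Sigma_B$ for every $e\in E$.

\textsc{Goal:} Label $A$ from $\Sigma_A$ and $B$ from $\Sigma_B$ so as to satisfy as many edges as possible. An edge $e=(a,b)$ is satisfied if $\pi_e$ sends the label of $a$ to the label of $b$.\\

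The \emph{value} of a game is the largest fraction of edges that a labeling satisfies, and a game of value $1$ is \emph{satisfiable}. The \emph{size} $N$ is the number of vertices times the size of the larger alphabet. A reduction from \textsc{Sat} has \emph{error} $\varepsilon$ if it maps satisfiable formulas to satisfiable games and all other formulas to games of value at most $\varepsilon$.

There are two classical routes to small error. Parallel repetition~\cite{Raz} of the PCP theorem~\cite{AS,ALMSS} turns a formula of size $n$ into a game of size $n^{O(\log(1/\varepsilon))}$, which is polynomial only for constant $\varepsilon$. Two-query composition~\cite{MR,DH} keeps the graph small, but its alphabet has size $\exp(\mathrm{poly}(1/\varepsilon))$. By combining the two, Dinur and Steurer~\cite{DS} obtained NP-hardness with $\varepsilon=(\log n)^{-c}$ for every constant $c$. To our knowledge, this is the smallest error published for a polynomial-time reduction. The recent work on short PCPs~\cite{BMVY,DOV} and on $d$-to-$1$ games~\cite{FMW} concerns constant error.

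Much smaller error is believed possible. The Projection Games Conjecture~\cite{M}, a two-query form of the Sliding Scale Conjecture~\cite{BGLR}, asks for error as small as $n^{-\Omega(1)}$ with an alphabet of size $\mathrm{poly}(1/\varepsilon)$. With a larger constant number of queries, error $2^{-(\log n)^{\beta}}$ has long been known for every $\beta<1$~\cite{DFKRS}. For projection games, however, hardness beyond polylogarithmic factors has required superpolynomial reductions. The strongest such results~\cite{MaR,Din} assume the exponential time hypothesis or its gap version, and a refutation of that hypothesis has recently been announced (see~\cite{SH}).

On the algorithmic side, Manurangsi and Moshkovitz~\cite{MM} gave an $O(N^{1/4})$-approximation for satisfiable games, improving on~\cite{CHK}. The exponent was later lowered to about $0.233$~\cite{CMMV}. The first question raised in~\cite{MM} is how the alphabet size, the blow-up and the error can be traded against each other. We address two parts of it:
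\begin{enumerate}
\item Can a polynomial-time reduction have error below every power of $1/\log n$?
\item When the error is $1/n$, is the size $n^{\Theta(\log n)}$ of parallel repetition needed?
\end{enumerate}

\section{Our Results}

\subsection{Smaller Error in Polynomial Time}

Our main theorem answers the first question.

\begin{theorem}\label{t:main}
There is a deterministic polynomial-time reduction from \textsc{Sat} on inputs of size $n$ to projection games, with error $2^{-\Omega(\sqrt{\log n})}$. Hence, for some constant $c>0$, it is NP-hard to distinguish satisfiable projection games of size $N$ from those of value at most $2^{-c\sqrt{\log N}}$.
\end{theorem}

Our graphs are biregular. The standard averaging argument~\cite{Kor} therefore gives the same NP-hardness, with a smaller $c$, for the covering version \textsc{Min-Rep}.

In terms of the error $\varepsilon$ of Theorem~\ref{t:main}, the alphabets have sizes $|\Sigma_A|=2^{O(\log^2(1/\varepsilon))}$ and $|\Sigma_B|=\mathrm{poly}(1/\varepsilon)$. So the exponential dependence on $1/\varepsilon$ in~\cite{MR,DH} becomes quasi-polynomial. We do not prove the Projection Games Conjecture: it asks for smaller error and a smaller alphabet than we achieve.

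\subsection{Smaller Blow-up for Every Error}

If a projection game has value at most $\delta$, then its $t$-fold parallel repetition has value at most $(4\delta)^{t/4}$~\cite{DS}. Applying this to Theorem~\ref{t:main} answers the second question.

\begin{corollary}
For every $\varepsilon\in(0,1)$, \textsc{Sat} reduces to projection games with error $\varepsilon$ in time $n^{O(1+\log(1/\varepsilon)/\sqrt{\log n})}$. In particular, error $1/n$ is attained at size $n^{O(\sqrt{\log n})}$.
\end{corollary}

\subsection{Techniques and Related Work}

A line-versus-point test over $\F_q$ has error $q^{-\Omega(1)}$. But if $\F_q^m$ has polynomial size, a polynomial that encodes $n$ bits needs degree $q^{\Omega(1)}$, and the alphabet becomes exponential. We replace $\F_q^m$ by a geometry in which degree $O(\log q)$ suffices. Let $q=2^k$ with $k=\Theta(\sqrt{\log n})$. The proof has four steps.

\begin{enumerate}
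\item {\bf A geometry of matrices (Section~\ref{s:geometry}).} We build an expanding geometry with $2^{O(k^2)}$ points. Each point carries a $k\times k$ matrix over $\F_q$. Within a plane the matrix moves in rank-one directions, and every binary matrix occurs at some point.

\item {\bf Small degree in rank-one directions (Section~\ref{s:degree}).} A minor has degree one in a rank-one direction. Using products of $O(k)$ minors, we store one bit at each of the $2^{k^2}$ binary matrices, and we express \textsc{Sat} by identities among such polynomials.

\item {\bf From local lists to global lists (Section~\ref{s:lists}).} If short lists of local solutions are consistent almost everywhere, then some choice of lists is consistent everywhere. This reaches the rare points that carry binary matrices.

\item {\bf The game (Section~\ref{s:game}).} A label in $A$ is a pair of univariate polynomials of degree $O(k)$, so it has $O(k^2)=O(\log n)$ bits. A labeling that satisfies a $q^{-c}$ fraction of the edges, for a small constant $c$, yields the lists needed in step 3.
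\end{enumerate}

Our geometry is a coset complex in the style of Kaufman and Oppenheim~\cite{KO}. Dinur, Liu and Zhang~\cite{DLZ} studied codes on those complexes with Reed--Solomon local constraints. What we add is a twist by the Frobenius map, which yields polynomial dimension at logarithmic local degree. The cocycle that defines our matrices is modeled on Tate's treatment of residues~\cite{Tate}, and the product of minors in Lemma~\ref{l:interpolate} is familiar from Frobenius splitting~\cite{Knu}. Step 3 adapts the local correction arguments of~\cite{DDHR,DELLM,DLZ} to lists. Consistent lists also underlie the low-error agreement tests of~\cite{DD,BM}. Step 4 uses sum-check~\cite{LFKN}, curves through query points~\cite{ALMSS} and low-degree testing~\cite{RS,ArSu,HKSS}.

\section{Conventions}

We use the following notation.
\begin{itemize}
\item Let $\F$ be the field with $q=2^k$ elements. Asymptotic notation refers to $k\to\infty$, and $k$ is always assumed to be large enough. A \emph{binary} matrix has entries in $\F_2$.
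\item A \emph{polynomial map} is a tuple of polynomials, and its degree is their largest total degree. Distinct maps of degree at most $D$ agree on at most a $D/q$ fraction of $\F^d$.
\item Let $\agr(f,\phi)$ be the fraction of points at which $f=\phi$.
\item A family of affine subspaces of $\F^d$, all of the same positive dimension, is \emph{well spread} if two independent points of a random member are within statistical distance $O(1/q)$ of two independent points of $\F^d$.
\item A \emph{$\lambda$-expander} is a regular bipartite graph whose normalized biadjacency matrix has second singular value at most $\lambda$. We fix $\lambda=4q^{-1/2}$.
\end{itemize}

We record two standard facts. The first follows from inclusion--exclusion.

\begin{observation}\label{o:johnson}
Suppose that any two members of a family of partial functions agree on at most a $\delta$ fraction of the domain, and let $\theta\ge2\sqrt\delta$. Then at most $2/\theta$ members have agreement at least $\theta$ with a given function.
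\end{observation}

\begin{observation}\label{o:expander}
Let $(v,v')$ be a random directed edge of a $\lambda$-expander.
\begin{enumerate}
\item If $\psi,\psi'\ge0$, then $\E[\psi(v)\psi'(v')]\le2\E[\psi]\E[\psi']+\lambda\sqrt{\E[\psi^2]\E[\psi'^2]}$.
\item If the vertices are colored and at most a $\beta$ fraction of the edges are bichromatic, then some color class has measure at least $1-2\beta$.
\end{enumerate}
\end{observation}

Both parts follow from the spectral decomposition. For the second, classes of measures $\mu_i$ satisfy $1-\beta\le\lambda+(1-\lambda)\sum_i\mu_i^2$.

The proof of Theorem~\ref{t:main} uses three published theorems. The first is a weakened form of the main result of~\cite{DFKRS}.

\begin{theorem}[\cite{DFKRS}]\label{t:dfkrs}
There is a polynomial-time reduction from \textsc{Sat} on inputs of size $n$ to systems of quadratic equations over a finite field of size $n^{O(1)}$, in which each equation involves $O(1)$ variables. A satisfiable formula gives a solvable system. For an unsatisfiable formula, every assignment satisfies at most a $2^{-\Omega(\sqrt{\log n})}$ fraction of the equations.
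\end{theorem}

\begin{theorem}[\cite{HKSS}]\label{t:ldt}
There is a constant $\tau\in(0,1]$ for which the following holds. Let $f:\F^d\to\F$ and $\delta>\delta_0>(D/q)^\tau$. Suppose that each line $\ell$ has a polynomial $g_\ell$ of degree at most $D$, and that $g_\ell(x)=f(x)$ with probability at least $\delta$ for a random point $x$ and a random line $\ell$ through it. Then $\agr(f,\phi)\ge\delta-\delta_0$ for some polynomial $\phi$ of degree at most $D$.
\end{theorem}

\begin{theorem}[\cite{Opp}]\label{t:trickle}
Consider a connected pure two-dimensional simplicial complex, with each edge weighted by the number of triangles containing it. If the random walk on every vertex link has second largest eigenvalue at most $\lambda_0<1$, then the random walk on the $1$-skeleton has second largest eigenvalue at most $\lambda_0/(1-\lambda_0)$.
\end{theorem}

\section{A Geometry of Matrices}\label{s:geometry}

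In this section we construct the geometry. The idea is to attach to each point a quantity $z$ for which $z^2+z$ is determined by a small amount of other data. Then $z$ can range over $\F$ while costing only one extra bit to describe.

\begin{lemma}\label{l:geometry}
In time $2^{O(k^2)}$ one can construct an incidence structure of points, lines and planes, together with a matrix $Z(p)\in\F^{k\times k}$ for each point $p$, such that the following hold.
\begin{enumerate}
\item Each plane is positive or negative. Every line belongs to exactly one plane of each sign, and every point belongs to $q^2$ planes of each sign.
\item The points of each plane are identified with $\F^2$, and its lines are the $q^2$ non-vertical lines. On a line, the first coordinates given by its two planes differ by an additive constant.
\item The graph whose vertices are the planes and whose edges are the lines is a $\lambda$-expander. So is the graph formed by the planes and lines through any one point.
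\item On each plane, $Z(x,y)=Z(0,0)+xR+yR'$ for matrices $R,R'$ of rank at most one.
\item Every binary $k\times k$ matrix equals $Z(p)$ for some point $p$.
\end{enumerate}
\end{lemma}

\begin{proof}
\emph{The group.} We work with matrices over $\F$ whose rows and columns are indexed by $\mathbb Z$. Write $E_{a,b}$ for the matrix units. For $a<b$ with $a\not\equiv b\pmod 3$, and for $t\in\F$, let
\[
e_{a,b}(t)=\mathrm{Id}+\sum_{j\in\mathbb Z}t^{2^j}E_{a+3j,\,b+3j}.
\]
Negative $j$ makes sense because squaring is an automorphism of $\F$. We have $e_{a,b}(t)e_{a,b}(t')=e_{a,b}(t+t')$. If $a<b<c$ are distinct modulo $3$, then
\begin{equation}\label{e:commutator}
[e_{a,b}(t),e_{b,c}(t')]=e_{a,c}(tt').
\end{equation}
Let $X_a=\{e_{a,a+1}(t):t\in\F\}$, which depends only on $a$ modulo $3$. Let $\Gamma$ be the group generated by $X_0,X_1,X_2$. Every $\gamma\in\Gamma$ has finitely many nonzero diagonals and satisfies $\gamma_{a+3,b+3}=\gamma_{a,b}^2$.

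The group $\Gamma$ contains every $e_{a,c}(t)$. This follows from~\eqref{e:commutator} by induction on $c-a$: take $b=a+1$ if $c-a\equiv2$, and $b=a+2$ if $c-a\equiv1$ and $c-a\ge4$.

Let $\cV$ be the set of sequences $u:\mathbb Z\to\F$ with $u_{a+3}=u_a^2$. Any three consecutive entries can be chosen freely and determine the rest. So $\cV$ has dimension $3k$ over $\F_2$, and its members have period $3k$. Multiplication by $\gamma\in\Gamma$ preserves $\cV$, for both row and column vectors.

Let $P$ be the diagonal projection onto the indices $a\le0$. The matrix
\[
K_\gamma=\gamma P\gamma^{-1}-P=(\gamma P-P\gamma)\gamma^{-1}
\]
has finitely many nonzero entries. For a row vector $u\in\cV$ and a column vector $w\in\cV$, put $z_\gamma(u,w)=uK_\gamma w$. Since $K_{\gamma h}=K_\gamma+\gamma K_h\gamma^{-1}$, we have
\begin{equation}\label{e:cocycle}
z_{\gamma h}(u,w)=z_\gamma(u,w)+z_h(u\gamma,\gamma^{-1}w).
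\end{equation}
Hence $(u,w,z)\mapsto(u\gamma,\gamma^{-1}w,z+z_\gamma(u,w))$ is a right action of $\Gamma$ on $\cV\times\cV\times\F$. Let $G$ be the quotient of $\Gamma$ by the kernel of this action.

We now bound $|G|$. Squaring shifts all indices by three. Thus $z_\gamma(u,w)^2$ is given by the formula for $z_\gamma(u,w)$ with $P$ replaced by the projection onto the indices $a\le3$. Adding the two formulas gives
\[
z_\gamma(u,w)^2+z_\gamma(u,w)=\sum_{a=1}^3\big((u\gamma)_a(\gamma^{-1}w)_a+u_aw_a\big).
\]
So the two $\F_2$-linear maps $u\mapsto u\gamma$ and $w\mapsto\gamma^{-1}w$ determine $z_\gamma$ up to an $\F_2$-bilinear form with values in $\F_2$. It follows that $|G|\le2^{27k^2}$. An element of $G$ is described by two linear maps and one bilinear map, so we can list $G$ in time $2^{O(k^2)}$ by repeatedly multiplying generators.

\medskip
\emph{Points, lines and planes.} Let
\[
H_\circ=\langle X_1,X_2\rangle,\qquad H_+=\langle X_0,X_1\rangle,\qquad H_-=\langle X_{-1},X_0\rangle.
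\]
These groups are block diagonal. Their blocks are the translates by $3\mathbb Z$ of $\{1,2,3\}$, $\{0,1,2\}$ and $\{-1,0,1\}$, respectively. Each is isomorphic to the group of $3\times3$ upper unitriangular matrices over $\F$.

A matrix supported on the positions $(a,b)$ with $0\le b-a\le2$ is determined by its action on $\cV$, because three consecutive entries of $u$ are free. Thus $H_\circ\cup H_+\cup H_-$ embeds in $G$, and in $G$ we have
\[
H_+\cap H_-=X_0,\qquad H_\circ\cap H_+=X_1,\qquad H_\circ\cap H_-=X_2.
\]
The points are the cosets $\gamma H_\circ$ in $G$, the lines are the cosets $\gamma X_0$, and the planes are the cosets $\gamma H_\pm$. Two objects are incident if they intersect. This gives property 1.

Fix a representative $\gamma$ of each plane. Give the coordinates $(x,y)$ to the point $\gamma h_\pm(x,y)H_\circ$, where
\[
h_+(x,y)=e_{0,1}(x)e_{0,2}(y),\qquad h_-(x,y)=e_{0,1}(x)e_{-1,1}(y).
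\]
The elements $h_\pm(x,y)$ represent the cosets of $H_\pm\cap H_\circ$ in $H_\pm$. In these coordinates, left multiplication by $H_\pm$ gives exactly the maps $(x,y)\mapsto(x+a,y+bx+c)$ with $a,b,c\in\F$. The lines of the plane are the images of $\{(t,0):t\in\F\}$ under these maps. On the line $\gamma'X_0$, the first coordinate of $\gamma'e_{0,1}(t)H_\circ$ is $t$ plus a constant, in either plane. This gives property 2.

\medskip
\emph{Expansion.} Consider the complex with triangles $\{\gamma H_\circ,\gamma H_+,\gamma H_-\}$ for $\gamma\in G$. It is connected because the three subgroups generate $G$. Each link is the coset graph of the unitriangular group with respect to its two generating subgroups. As above, this is the incidence graph of the points and non-vertical lines of $\F^2$.

The two-step walk on points in this graph has eigenvalue $0$ on the mean-zero functions of $x$. It has eigenvalue $1/q$ on the functions with mean zero on every vertical line. So every link is a $q^{-1/2}$-expander.

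By Theorem~\ref{t:trickle}, the $1$-skeleton has second eigenvalue at most $2q^{-1/2}$. Take mean-zero functions $\psi_+$ and $\psi_-$ of unit norm on the positive and negative planes, and extend them by zero. The Rayleigh quotient of $\psi_++\psi_-$ is $\frac12\E_\gamma[\psi_+(\gamma H_+)\psi_-(\gamma H_-)]$. This expectation is therefore at most $\lambda$, which gives property 3.

\medskip
\emph{The matrices.} Fix a basis $\nu_1,\dots,\nu_k$ of $\F$ over $\F_2$. Choose $u^i,w^i\in\cV$ with $u^i_0=w^i_1=\nu_i$, and define
\[
Z(\gamma H_\circ)_{i,j}=z_\gamma(u^i,w^j).
\]
This is well defined by~\eqref{e:cocycle}, since $H_\circ$ commutes with $P$. Direct calculation gives
\[
K_{h_+(x,y)}=xE_{0,1}+yE_{0,2},\qquad K_{h_-(x,y)}=xE_{0,1}+yE_{-1,1}.
\]
By~\eqref{e:cocycle}, $Z$ is affine on each plane, and the coefficients of $x$ and $y$ have the form $\big((u^i\gamma)_a(\gamma^{-1}w^j)_b\big)_{i,j}$. Such a matrix has rank at most one, which gives property 4.

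Finally, let $b=1+3m$ with $m\ge0$, and let $\gamma=e_{0,b}(t)e_{0,b+3k}(t)$. Since sequences in $\cV$ have period $3k$, the two factors act in the same way on them. Hence $u\gamma=u$ and $\gamma^{-1}w=w$. The matrix $K_\gamma$ consists of the entries of $\gamma$ whose row index is at most $0$ and whose column index is positive. Therefore
\[
z_\gamma(u,w)=\sum_{j=-m}^{0}(tu_0w_b)^{2^j}+\sum_{j=-m-k}^{0}(tu_0w_b)^{2^j}=\Tr\big(t\,u_0\,w_1^{2^m}\big),
\]
where $\Tr:\F\to\F_2$ is the trace. By~\eqref{e:cocycle}, these forms add when such elements are multiplied. Every $\F_2$-linear map on $\F$ has the form $w_1\mapsto\sum_{m<k}t_mw_1^{2^m}$. So we obtain every $\F_2$-valued bilinear form in $(u_0,w_1)$, which gives property 5.
\qed\end{proof}

\section{Polynomials of Small Rank-One Degree}\label{s:degree}

In this section, $Z$ is a $k\times k'$ matrix of variables with $k'=O(k)$.

\begin{definition}
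The \emph{rank-one degree} $\rdeg f$ of a polynomial $f(Z)$ is the largest degree in $t$ of $f(Z+tR)$, over all matrices $R$ of rank at most one with entries in the algebraic closure $\overline\F$.
\end{definition}

A minor of $Z$ has rank-one degree one. The rank-one degree is subadditive under products. It does not increase under linear combinations, translations, or passing to a divisor of a nonzero polynomial. If the matrices $R_i$ have rank at most one, then $f(Z+\sum_it_iR_i)$ has degree at most $\rdeg f$ in each $t_i$.

\subsection{Interpolation and Vanishing}

Multilinear interpolation has degree $kk'$. We first show that rank-one degree $O(k)$ is enough.

\begin{lemma}\label{l:interpolate}
There is a polynomial $\delta(Z)$ of rank-one degree $O(k)$ that equals $1$ at the zero matrix and $0$ at all other binary matrices. It can be evaluated in time $2^{O(k^2)}$. Consequently, every function $f$ on binary matrices extends to the polynomial $\sum_Mf(M)\delta(Z+M)$, which has rank-one degree $O(k)$.
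\end{lemma}

\begin{proof}
Each of the $k+k'-1$ diagonals of $Z$ is the main diagonal of a contiguous square submatrix. Let $g$ be the product of the determinants of these submatrices. Then $\rdeg g<k+k'$, and $g$ is homogeneous of degree $kk'$.

Give $Z_{a,b}$ the weight $ab$. By the rearrangement inequality, the main diagonal is the unique heaviest term of each determinant. So $\prod_{a,b}Z_{a,b}$ has coefficient $1$ in $g$. Every other monomial of $g$ misses a variable, and hence sums to zero over the binary matrices. Thus $\sum_Mg(M)=1$.

Let $\delta(Z)=\sum_Mg(M)g(Z+M)$. Then $\delta(0)=(\sum_Mg(M))^2=1$. At a nonzero binary matrix $M'$, the terms for $M$ and $M+M'$ cancel.
\qed\end{proof}

Let $\wp(Z)$ be the matrix with entries $Z_{a,b}^2+Z_{a,b}$. Write $R^{(j)}$ for the result of raising each entry of $R$ to the power $2^j$. This operation preserves rank.

\begin{lemma}\label{l:descent}
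If $f(Z)=g(\wp(Z))$ for a polynomial $g$ over $\overline\F$, then $\rdeg g\le\rdeg f$.
\end{lemma}

\begin{proof}
Let $h=\rdeg f$. Fix matrices $U$ and $R$ over $\overline\F$, with $R$ of rank at most one. Choose $Z_0$ with $\wp(Z_0)=U$, and choose $J$ with $2^J>\deg g$. Since $\wp$ is additive, telescoping gives
\[
f\Big(Z_0+\sum_{j=0}^{J-1}s^{2^j}R^{(j-J)}\Big)=g\big(U+s^{2^J}R+sR^{(-J)}\big).
\]
The left side has degree at most $2^Jh$ in $s$.

Write $g(U+tR+sR^{(-J)})=\sum_it^ig_i(s)$. Each $g_i$ has degree less than $2^J$, so no terms cancel when we substitute $t=s^{2^J}$. Hence $g_i=0$ for $i>h$. Setting $s=0$ proves the lemma.
\qed\end{proof}

We can now certify, with small rank-one degree, that a polynomial vanishes on all binary matrices.

\begin{lemma}\label{l:vanish}
Suppose that $f\in\F[Z]$ has rank-one degree $O(k)$ and vanishes on all binary matrices. Then $f=\sum_{a,b}\wp(Z)_{a,b}\,Q_{a,b}(Z)$ for polynomials $Q_{a,b}\in\F[Z]$ of rank-one degree $O(k)$.
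\end{lemma}

\begin{proof}
Let $T$ be a second matrix of variables. The sum below is unchanged when $1$ is added to an entry of $Z$. A polynomial that is invariant under $z\mapsto z+1$ is a polynomial in $z^2+z$. Hence there is a polynomial $g(T,U)$ with
\[
\sum_{M\text{ binary}}\delta(T+Z+M)f(Z+M)=g(T,\wp(Z)).
\]
Setting $T=Z$ gives $g(Z,\wp(Z))=f(Z)$, and setting $Z=0$ gives $g(T,0)=0$.

For every fixed $U$ over $\overline\F$, the polynomial $g(\cdot,U)$ is a combination of translates of $\delta$, so it has rank-one degree $O(k)$. By Lemma~\ref{l:descent}, so does $g(T,\cdot)$ for every fixed $T$.

List the entries $U_1,U_2,\dots$ of $U$ row by row. Let $U^{[i]}$ be obtained by keeping the first $i$ entries and replacing the rest by zero. Define the polynomials
\[
g_i(T,U)=\frac{g(T,U^{[i]})-g(T,U^{[i-1]})}{U_i},
\]
so that $g=\sum_iU_ig_i$. If $R$ has rank one, then $R^{[i]}$ has rank at most two. So each $g_i$ has rank-one degree $O(k)$ in $T$ and in $U$.

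Put $Q_i(Z)=g_i(Z,\wp(Z))$. Then $f=\sum_i\wp(Z)_iQ_i$. Since $\wp(Z+tR)=\wp(Z)+tR+t^2R^{(1)}$, each $Q_i$ has rank-one degree $O(k)$.
\qed\end{proof}

\subsection{An Algebraic Form of \textsc{Sat}}

Given a formula of size $n$, apply Theorem~\ref{t:dfkrs}. We call the resulting equations \emph{constraints}. By adding dummy variables, we may assume that each constraint involves exactly $r-1$ distinct variables, where $r$ is a constant. Choose $k=\Theta(\sqrt{\log n})$ so that all variables and constraints can be given distinct binary $k\times k$ matrices as names.

From now on, $Z=(Z_1|\cdots|Z_r)$ consists of $r$ blocks of size $k\times k$. Let $\omega$ generate $\F^*$. For a large enough constant $s$, put
\[
\Omega=\{1,\omega,\dots,\omega^{k-1}\},\qquad I=\Omega^s,\qquad I_j=\{\omega^j\}\times\Omega^{s-1}\quad(1\le j<r).
\]
Let $\mathbf 1=(1,\dots,1)\in I$. We consider systems of the following form in unknowns $(y_i)_{i\in I}$:
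\begin{equation}\label{e:system}
y_{\mathbf 1}=1,\qquad\sum_{i,i'\in I}c_{\ell,i,i'}(Z)\,y_iy_{i'}=0\quad\text{for all }\ell\in I.
\end{equation}

\begin{lemma}\label{l:system}
There are a constant $c_1>0$ and polynomials $c_{\ell,i,i'}(Z)$ of rank-one degree $O(k)$, which can be evaluated in time $n^{O(1)}$, such that the following hold.
\begin{enumerate}
\item If the formula is satisfiable, then~\eqref{e:system} holds identically for some polynomials $y_i(Z)$ of rank-one degree $O(k)$, where $y_i$ involves only $Z_j$ for $i\in I_j$.
\item Suppose we are given a set $\Lambda_j(M_j)\subseteq\F^{I_j}$ of size at most $q^{c_1}$ for each $j<r$ and each binary $k\times k$ matrix $M_j$. Suppose that at every binary $Z=(M_1|\cdots|M_r)$, some $y\in\F^I$ satisfies~\eqref{e:system} and has $y|_{I_j}\in\Lambda_j(M_j)$ for all $j<r$. Then the formula is satisfiable.
\end{enumerate}
\end{lemma}

\begin{proof}
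Each constraint is checked by a Boolean circuit of size $k^{O(1)}$ that reads the binary encodings of its $r-1$ variables. We reserve fixed indices in $I_j$ for the bits of the $j$-th variable, and further indices for the gates.

Suppose that $M_r$ names a constraint whose variables, in order, are named $M_1,\dots,M_{r-1}$. To $M=(M_1|\cdots|M_r)$ we attach $k^{O(1)}$ quadratic equations. They say that the input bits satisfy $y_i^2=y_i$, that each gate is computed correctly, and that the output is $1$. We make them homogeneous using $y_{\mathbf 1}$. To every other binary $M$ we attach only equations $0=0$.

Extend each coefficient from binary matrices to a polynomial by Lemma~\ref{l:interpolate}. This gives quadratic forms $F_\ell(Z;y)$. The $\ell$-th equation of~\eqref{e:system} is
\[
F_\ell(Z;y)+\sum_{a,b}\wp(Z)_{a,b}\,y_{(\ell,a,b)}\,y_{\mathbf 1}=0,
\]
where the $(\ell,a,b)$ are new indices. For large $s$, the equations can be indexed by $I$, and the gates and new indices fit in $I$ outside $\{\mathbf 1\}\cup\bigcup_jI_j$. All unused coefficients and unknowns are set to zero.

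For part 1, fix a solution of the constraints. For $i\in I_j$, use Lemma~\ref{l:interpolate} to interpolate the relevant bit of the variable named $M_j$, as a polynomial in $Z_j$. (Use $0$ if $M_j$ names no variable.) Interpolate the gate values as polynomials in $Z$. Each $F_\ell(Z;y(Z))$ then has rank-one degree $O(k)$ and vanishes on the binary matrices. Lemma~\ref{l:vanish} supplies the polynomials $y_{(\ell,a,b)}$.

For part 2, give the variable named $M'$ the list of all values encoded by members of $\bigcup_j\Lambda_j(M')$. Since $\wp$ vanishes on binary matrices, every constraint is satisfied by some choice of values from the lists of its variables. Choose a random value from each nonempty list. In expectation, this satisfies at least an $(rq^{c_1})^{-r}$ fraction of the constraints. For small $c_1$, this exceeds the bound in Theorem~\ref{t:dfkrs}.
\qed\end{proof}

\section{From Local Lists to Global Lists}\label{s:lists}

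In this section we show that short lists of local solutions that are almost everywhere consistent exist only for satisfiable formulas. Let $c_0=\min(\tau/6,1/12)$, with $\tau$ as in Theorem~\ref{t:ldt}, and fix $\rho=q^{-c_0}$.

\subsection{Lifting Polynomials From Subspaces}

We need a list-decoding form of Theorem~\ref{t:ldt} for maps with many coordinates.

\begin{lemma}\label{l:lift}
Let $d\ge2$ be a constant, let $m,D\le k^{O(1)}$, and let $f:\F^d\to\F^m$. Let $\Phi$ be the set of polynomial maps $\phi$ of degree at most $D$ with $\agr(f,\phi)\ge\rho/2$. A random member $W$ of a well spread family has the following properties with probability at least $1-\rho$.
\begin{enumerate}
\item Every map on $W$ of degree at most $D$ that has agreement at least $\rho$ with $f|_W$ is the restriction of a member of $\Phi$.
\item Every $\phi\in\Phi$ satisfies $|\agr(f|_W,\phi|_W)-\agr(f,\phi)|\le\rho/2$.
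\item Distinct members of $\Phi$ have distinct restrictions to $W$.
\end{enumerate}
\end{lemma}

\begin{proof}
All polynomials in this proof have degree at most $D$. Put $\delta=\rho^3$, so that $\delta\ge q^{-1/4}$ and $\delta>(D/q)^\tau$. Let $\cL_i$ be the set of polynomials that have agreement at least $\delta$ with the coordinate $f_i$. By Observation~\ref{o:johnson}, $|\cL_i|\le2/\delta$.

We first treat a single coordinate $i$. Call $x$ \emph{explained} if $f_i(x)=\phi(x)$ for some $\phi\in\cL_i$. Replace the values of $f_i$ at explained points by independent random values. There are only $2^{k^{O(1)}}$ polynomials. So, by Hoeffding's inequality and a union bound, some outcome has agreement less than $2\delta$ with all of them.

For a line $\ell$, let $\nu(\ell)$ be the largest fraction of its points that are unexplained and at which a single polynomial on $\ell$ agrees with $f_i$. Theorem~\ref{t:ldt}, applied to the modified function, gives $\E_\ell\nu(\ell)<3\delta$.

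Say that $W$ \emph{fails} if some polynomial on $W$ has agreement at least $\rho$ with $f_i$ and is not the restriction of a member of $\cL_i$. Such a polynomial agrees with $f_i$ on a set of unexplained points of measure at least $\rho-|\cL_i|D/q\ge\rho/2$ in $W$. So the average of $\nu$ over the lines of $W$ is at least $\rho/2$. A random line in a random $W$ is within distance $O(1/q)$ of a uniform line. Hence $W$ fails with probability at most $7\delta/\rho=7\rho^2$. With probability $1-o(\rho)$, it fails for no $i$.

Now we combine the coordinates. Let $\mathcal T=\prod_i\cL_i$, which contains $\Phi$. Let $U$ be the set of points at which two distinct members of some $\cL_i$ agree. Write $\mu$ and $\mu_W$ for the uniform measures on $\F^d$ and $W$. Both $\mu(U)$ and $\E_W\mu_W(U)$ are at most $4mD/(\delta^2q)+O(1/q)\le q^{-1/3}$.

The sets $A_\phi=\{x\notin U:f(x)=\phi(x)\}$, for $\phi\in\mathcal T$, are disjoint. Expanding the square and using that the family is well spread, we get
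\[
\E_W\sum_{\phi\in\mathcal T}\big(\mu_W(A_\phi)-\mu(A_\phi)\big)^2=O(1/q).
\]
By Markov's inequality, with probability $1-o(\rho)$ we have $\mu_W(U)\le\rho/4$ and $|\mu_W(A_\phi)-\mu(A_\phi)|\le\rho/4$ for all $\phi\in\mathcal T$. Properties 2 and 3 then hold for all of $\mathcal T$. If, in addition, $W$ fails for no $i$, then a map as in property 1 is the restriction of some $\phi\in\mathcal T$. This $\phi$ has $\agr(f,\phi)\ge\rho/2$, so it lies in $\Phi$.
\qed\end{proof}

\subsection{Correcting the Lists}

We take the product of $r$ copies of the geometry of Lemma~\ref{l:geometry}.
\begin{itemize}
\item A \emph{site} is an $r$-tuple $p$ of points. It carries the matrix $Z(p)=(Z(p_1)|\cdots|Z(p_r))$.
\item A \emph{cell} is a product of $r$ planes of the same sign. It is identified with $\F^{2r}$.
\item A \emph{wall} is a product of $r$ lines. It belongs to exactly two cells.
\end{itemize}
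The walls of a cell form a well spread family. A polynomial in $Z$ of rank-one degree $O(k)$ restricts to a polynomial of degree $O(k)$ on every cell.

Tensor powers preserve the second singular value. So the following are $\lambda$-expanders: the graph of all cells and walls, the graph of the cells and walls through one site, and the incidence graph of the sites and walls of one cell.

Fix any degree bound $D=O(k)$. For sites $p,p'$, let $p^{[j]}$ be the site whose $j$-th component is $p_j$ and whose other components are those of $p'$.

\begin{definition}
A \emph{solution} on a cell or wall is a polynomial map $y$ from it to $\F^I$, of degree at most $D$, such that $y(p)$ satisfies~\eqref{e:system} at $Z(p)$ for every site $p$, and $y_i(p)$ depends only on $p_j$ for $i\in I_j$.
\end{definition}

\begin{observation}\label{o:restrict}
A map of degree at most $D$ on a cell that is not a solution restricts to a solution on at most an $O(k/q)$ fraction of the walls.
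\end{observation}

Indeed, an equation of~\eqref{e:system} or a difference $y_i(p)-y_i(p^{[j]})$ gives a nonzero polynomial of degree $O(k)$ in $(p,p')$, and the walls are well spread.

An \emph{$L$-assignment} gives each cell either a multiset of exactly $L$ solutions or the symbol $\bot$. A wall is \emph{bad} if one of its cells has $\bot$, or if the multisets of its two cells have different restrictions to it.

\begin{lemma}\label{l:correct}
Let $1\le L\le\rho^{-1/2}$. If some $L$-assignment has an $o(1)$ fraction of bad walls, then some $L$-assignment has no bad walls.
\end{lemma}

\begin{proof}
Take an $L$-assignment that minimizes the fraction $\beta=o(1)$ of bad walls, and suppose that $\beta>0$. We first find a cell that disagrees with its neighbors while they agree with each other. We then repair it.

\medskip
\emph{Finding the cell.} For a site $p$, let $\beta_p$ be the fraction of bad walls among those through $p$. Color each cell through $p$ by the multiset of its values at $p$, or by $\bot$. By Observation~\ref{o:expander}, some color has measure at least $1-2\beta_p$. If this color is a multiset, call it $\cL_p$. Otherwise $\beta_p\ge1/3$, because $\bot$ has measure at most $\beta_p$. In that case let $\cL_p$ be any multiset of $L$ vectors.

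A cell \emph{deviates} at $p$ if its color is not $\cL_p$. Let $\dev(C)$ be the fraction of the sites of $C$ at which $C$ deviates, and let $\dev(C,W)$ be the same fraction within a wall $W$ of $C$. Let $\mu=\E\dev(C)$. By the previous paragraph, $\mu\le3\beta$.

Choose a random cell $C$ and a random wall $W$ of it, and let $C'$ be the other cell of $W$. Expansion inside a cell gives
\begin{equation}\label{e:variance}
\E\big(\dev(C,W)-\dev(C)\big)^2\le\lambda^2\mu,
\end{equation}
and the same holds for $C'$.

Two distinct multisets of $L$ solutions on a wall have the same multiset of values on at most a $4L^2D/q=o(1)$ fraction of its sites. So if $W$ is bad, then $\dev(C,W)\ge1/4$ or $\dev(C',W)\ge1/4$. Call $C$ \emph{heavy} if $\dev(C)\ge1/8$, and let $h$ be the fraction of heavy cells. By~\eqref{e:variance},
\[
\beta/2\le\Pr[\dev(C,W)\ge1/4]\le h+64\lambda^2\mu\le h+\beta/4.
\]
Thus $h\ge\beta/4>0$ and $\mu\le12h$. By~\eqref{e:variance}, Cauchy--Schwarz and Observation~\ref{o:expander},
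\begin{align*}
\E\big[1_{C\text{ heavy}}\dev(C',W)\big]
&\le\E\big[1_{C\text{ heavy}}\dev(C')\big]+\lambda\sqrt{h\mu}\\
&\le2h\mu+2\lambda\sqrt{h\mu}\\
&\le h(6\beta+7\lambda).
\end{align*}
So there is a heavy cell $C$ with $\E_W\dev(C',W)=o(1)$. Fix such a cell. A wall is bad whenever it has a site at which $C$ deviates and $C'$ does not. Hence at least a $1/8-o(1)$ fraction of the walls of $C$ are bad.

\medskip
\emph{Repairing the cell.} For each site $p$ of $C$, list the members of $\cL_p$ as $f_1(p),\dots,f_L(p)$. Apply Lemma~\ref{l:lift} to each $f_i$, and let $\Phi$ be the union of the resulting sets. By Observation~\ref{o:johnson}, $|\Phi|\le4L/\rho$.

For a $1-o(1)$ fraction of the walls $W$ we have $\dev(C',W)\le1/2$. For such a wall, let $\cL_W$ be the restriction to $W$ of the multiset of $C'$. Every member of $\cL_W$ has agreement at least $1/(2L)\ge\rho$ with some $f_i|_W$. Since $L\rho=o(1)$, Lemma~\ref{l:lift} shows that for a $1-o(1)$ fraction of the walls, $\cL_W$ is the restriction of a multiset $\Phi_W$ of members of $\Phi$.

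The members of $\Phi$ take distinct values on all but a $|\Phi|^2D/q=o(1)$ fraction of the sites. At such a site $p$, at most one multiset of members of $\Phi$ has the values $\cL_p$. Call it $\Phi_p$ if it exists. For a random wall $W$ and a random $p\in W$, we have $\Phi_p=\Phi_W$ with probability $1-o(1)$.

The walls are well spread, so two independent sites have the same $\Phi_p$ with probability $1-o(1)$. Hence a single multiset $\Phi^*$ equals $\Phi_p$ for almost all sites, and equals $\Phi_W$ for almost all walls. By Observation~\ref{o:restrict}, its members are solutions.

If we assign $\Phi^*$ to $C$, then only an $o(1)$ fraction of the walls of $C$ are bad, and no other wall is affected. This contradicts the minimality of $\beta$.
\qed\end{proof}

\begin{lemma}\label{l:decode}
Let $1\le L\le q^{c_1}$. If some $L$-assignment has no bad walls, then the formula is satisfiable.
\end{lemma}

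\begin{proof}
The cells through a site $p$ form a connected graph, so they all give the same multiset $\cL_p$ of values at $p$. Its members satisfy~\eqref{e:system} at $Z(p)$.

Consider the set $\{y|_{I_j}:y\in\cL_p\}$. If we move one component of $p$ other than $p_j$ within a plane, then the old and new sites lie in a common cell, so this set does not change. Any two points are joined by a sequence of such moves. Hence the set depends only on $p_j$.

For each binary $k\times k$ matrix, use Lemma~\ref{l:geometry} to choose a point that carries it. The sets attached to these points satisfy the hypothesis of part 2 of Lemma~\ref{l:system}.
\qed\end{proof}

\section{The Projection Game}\label{s:game}

In this section we define the game and prove Theorem~\ref{t:main}. A solution on a whole cell is too long to be a label. We therefore bundle the unknowns into one polynomial $Y$, check~\eqref{e:system} with the help of a second polynomial $S$, and restrict both to a curve.

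\subsection{The Construction}

Let $\hat c(Z,x,x',x'')$, with $x,x',x''\in\F^s$, interpolate the coefficients, so that $\hat c(Z,\ell,i,i')=c_{\ell,i,i'}(Z)$. We take it to have degree less than $k$ in each coordinate of $x$. We also take it to be divisible by each coordinate of $\xi=(x',x'')$, and to have degree at most $k$ in each of them. This is possible because $0\notin\Omega$.

Fix a cell $C$. For functions $Y,S$ on $C\times\F^{3s}$, abbreviate $Y(p,x,0,0)$ to $Y(p,x)$. A \emph{seed} is a tuple $\sigma=(p,p',x,x',x'')\in C^2\times\F^{3s}$. It determines the following checks, in which $\epsilon\xi$ is the coordinatewise product:
\begin{align}
\sum_{\epsilon\in\{1,\omega\}^{2s}}S(p,x,\epsilon\xi)&=\hat c(Z(p),x,\xi)\,Y(p,x')\,Y(p,x''),\label{e:c1}\\
\sum_{\epsilon\in\{1,\omega^k\}^{2s}}S(p,x,\epsilon)&=0,\label{e:c2}\\
Y(p,\mathbf 1)&=1,\label{e:c3}\\
Y\big(p,(\omega^j,x_2,\dots,x_s)\big)&=Y\big(p^{[j]},(\omega^j,x_2,\dots,x_s)\big)\qquad(1\le j<r).\label{e:c4}
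\end{align}
Summing the left side of~\eqref{e:c1} over $\xi\in\Omega^{2s}$ gives the left side of~\eqref{e:c2}, because the sum telescopes in each coordinate.

Let $v_1(\sigma),\dots,v_b(\sigma)\in C\times\F^{3s}$ be the arguments of $Y$ and $S$ in these checks, with one entry for each occurrence. Their number $b$ is a constant, and each is an affine function of $\sigma$. Let $D_0$ be a large enough constant times $k$. The game is as follows.
\begin{itemize}
\item The set $B$ consists of all pairs of a site and an element of $\F^{3s+1}$. Its alphabet is $\Sigma_B=\F^2$.
\item A vertex of $A$ consists of a cell $C$, a seed $\sigma$, distinct \emph{nodes} $t_1,\dots,t_b\in\F$, and vectors $\alpha,\alpha'\in\F^{2r+3s}$. Let $\chi_0$ be the curve of degree less than $b$ with $\chi_0(t_i)=v_i(\sigma)$. The vertex determines the curve in $C\times\F^{3s}$ given by
\[
\chi(t)=\chi_0(t)+\zeta(t)(\alpha t+\alpha'),\qquad\text{where }\zeta(t)=\prod_{i=1}^b(t-t_i).
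\]
\item This vertex is adjacent to $(\chi(t),t)\in B$ for every $t\in\F$ that is not a node.
\item The alphabet $\Sigma_A$ consists of the polynomial maps $g:\F\to\F^2$ of degree at most $D_0$. A label $g$ is \emph{legal} at a vertex if~\eqref{e:c1}--\eqref{e:c4} hold when $g(t_i)$ is used as the value of $(Y,S)$ in the $i$-th occurrence.
\item On the edge with parameter $t$, a legal label $g$ projects to $g(t)$. An illegal label projects in the same way as one fixed legal label of the vertex.
\end{itemize}
Legal labels exist because the nodes are distinct. By the last rule, we may assume that all labels are legal.

Every vertex of $A$ has degree $q-b$. The endpoint in $B$ of a random edge is uniform, so the graph is biregular. The graph and $\Sigma_A$ have size $2^{O(k^2)}=n^{O(1)}$, and the game can be written down in polynomial time.

\subsection{Completeness}

\begin{lemma}\label{l:complete}
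If the formula is satisfiable, then so is the game.
\end{lemma}

\begin{proof}
Take the polynomials $y_i(Z)$ from Lemma~\ref{l:system}. Let $Y(Z,x)$ interpolate them over $x\in I$, with degree less than $k$ in each coordinate of $x$.

In every monomial of $\hat c(Z,x,\xi)Y(Z,x')Y(Z,x'')$, the coordinates of $\xi$ have exponents $d_1,\dots,d_{2s}$ between $1$ and $2k$. Divide that monomial by $\prod_i(1+\omega^{d_i})$, which is nonzero, and let $S$ be the resulting polynomial.

Now substitute $Z=Z(p)$. Check~\eqref{e:c1} holds by construction. The left side of~\eqref{e:c2} therefore equals $\sum_{i,i'}\hat c(Z,x,i,i')y_iy_{i'}$. This has degree less than $k$ in each coordinate of $x$ and vanishes for $x\in I$, so it is zero. Checks~\eqref{e:c3} and~\eqref{e:c4} follow from Lemma~\ref{l:system}.

The pair $(Y,S)$ has degree $O(k)$ on $C\times\F^{3s}$ for every cell $C$. Label $B$ by its values, ignoring the last coordinate, and label $A$ by its restrictions to the curves $\chi$. All edges are satisfied.
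\qed\end{proof}

\subsection{Soundness}

Let $D=(b+1)D_0$, and use this degree bound in the definition of a solution. Let $\eta=q^{-c_2}$, where $c_2=\min(c_0/4,c_1/2)$. Fix a labeling of the game, and let $f:B\to\F^2$ be its restriction to $B$.

For a cell or wall $U$, put $\hat U=U\times\F^{3s+1}$. Let $\phi=(Y,S)$ be a polynomial map on $\hat U$ of degree at most $D$. We call $\phi$ \emph{valid} if the map
\[
y^\phi(p)=\big(Y(p,i,0,0,0)\big)_{i\in I}
\]
is a solution on $U$.

We first decode a single cell. The point is that the curves $\chi$ become lines after a change of coordinates.

\begin{lemma}\label{l:cell}
Suppose that at least an $\eta$ fraction of the edges at the vertices of $A$ with cell $C$ are satisfied. Then some valid map on $\hat C$ has agreement at least $\eta/4$ with $f|_{\hat C}$.
\end{lemma}

\begin{proof}
Write points of $\hat C$ as $(v,t)$, where $t$ is the last coordinate. Consider the rational maps $\hat C\to\F^2$ that have numerators of degree at most $D$ and a common denominator in $\F[t]$ of degree at most $D$. Write them in lowest terms. Let $\mathcal R$ be the set of those that have agreement at least $\eta/4$ with $f|_{\hat C}$. Two distinct such maps agree on at most a $2D/q$ fraction of $\hat C$, so $|\mathcal R|\le8/\eta$.

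Choose a random vertex of $A$ with cell $C$, and let $g$ be its label. With probability at least $\eta/2$, at least an $\eta/2$ fraction of its edges are satisfied.

For a fixed seed and fixed nodes, define $\Psi(v,t)=(\chi_0(t)+\zeta(t)v,\,t)$. This is a bijection on the set where $\zeta(t)\ne0$. It maps the line $t\mapsto(\alpha t+\alpha',t)$ to the curve $t\mapsto(\chi(t),t)$. As $\alpha$ and $\alpha'$ vary, these lines form a well spread family.

Apply Lemma~\ref{l:lift} to $f\circ\Psi$. With probability at least $\eta/2-\rho$ over the vertex, there is a map $\phi'$ of degree at most $D_0$ such that $g(t)=\phi'(\alpha t+\alpha',t)$ and $\agr(f\circ\Psi,\phi')\ge\eta/3$. In this event, the rational map
\[
\phi(v,t)=\phi'\Big(\frac{v-\chi_0(t)}{\zeta(t)},\,t\Big)
\]
belongs to $\mathcal R$, and its denominator divides $\zeta^{D_0}$.

The set $\mathcal R$ does not depend on the vertex. So the probability that some node is a root of the denominator of some member of $\mathcal R$ is $O(k/(\eta q))$. When this does not happen, $\phi$ is a polynomial map. Then $g(t)=\phi(\chi(t),t)$ holds identically. Since $g$ is legal, the values $\phi(v_i(\sigma),t_i)$ pass~\eqref{e:c1}--\eqref{e:c4}.

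For a fixed polynomial map $\phi\in\mathcal R$, these checks are polynomial equations of degree $O(k)$ in $(\sigma,t_1,\dots,t_b)$. Unless they are identities, they hold with probability $O(k/q)$. Since $\eta/2-\rho-O(k/(\eta q))>0$, they are identities for some polynomial map $\phi\in\mathcal R$.

Set $t_1=\dots=t_b=0$ in these identities. For $x\in I$, summing~\eqref{e:c1} over $\xi\in\Omega^{2s}$ and using~\eqref{e:c2} gives the quadratic equations of~\eqref{e:system} for $y^\phi$. Together with~\eqref{e:c3} and~\eqref{e:c4}, this shows that $\phi$ is valid.
\qed\end{proof}

Next we show that the maps decoded in different cells fit together.

\begin{lemma}\label{l:sound}
If the labeling satisfies at least a $2\eta$ fraction of the edges, then there is an $L$-assignment with $1\le L\le16/\eta$ that has an $o(1)$ fraction of bad walls.
\end{lemma}

\begin{proof}
Choose $\theta$ uniformly from $[\eta/8,\eta/4]$. For a cell or wall $U$, let $\cL(U)$ be the set of valid maps on $\hat U$ that have agreement at least $\theta$ with $f|_{\hat U}$. By Observation~\ref{o:johnson}, $|\cL(U)|\le16/\eta$. By Lemma~\ref{l:cell}, $\cL(C)$ is nonempty for at least an $\eta$ fraction of the cells.

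Fix a cell $C$, and choose a random wall $W$ of it. The subspaces $\hat W$ are well spread in $\hat C$. At most $32/\eta$ maps of degree at most $D$ have agreement at least $\eta/16$ with $f|_{\hat C}$. Call them \emph{candidates}. With probability $1-O(\rho/\eta^2)$, all of the following hold:
\begin{itemize}
\item No candidate has agreement within $\rho$ of $\theta$.
\item The conclusions of Lemma~\ref{l:lift} hold for $f|_{\hat C}$ and $\hat W$.
\item No invalid candidate becomes valid on $\hat W$ (Observation~\ref{o:restrict}).
\end{itemize}
In this case, restriction is a bijection from $\cL(C)$ to $\cL(W)$.

Since $\rho\le\eta^4$, we can fix $\theta$ so that restriction is a bijection for all but an $O(\eta^2)$ fraction of the pairs $(C,W)$. Color each cell $C$ by $|\cL(C)|$. By Observation~\ref{o:expander}, all but an $O(\eta^2)$ fraction of the cells have the same color $L$. Since an $\eta$ fraction of the lists are nonempty, $L\ge1$.

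Give each cell of color $L$ the multiset $\{y^\phi:\phi\in\cL(C)\}$, and give $\bot$ to the other cells. Only an $O(\eta^2)$ fraction of the walls are bad.
\qed\end{proof}

\subsection*{Proof of Theorem~\ref{t:main}}

\begin{proof}
The game is constructed in deterministic polynomial time. If the formula is satisfiable, then so is the game, by Lemma~\ref{l:complete}.

Conversely, suppose that the game has value at least $2\eta$. Lemma~\ref{l:sound} gives an $L$-assignment with an $o(1)$ fraction of bad walls, where
\[
1\le L\le16/\eta\le\min(\rho^{-1/2},q^{c_1}).
\]
By Lemma~\ref{l:correct}, some $L$-assignment has no bad walls. By Lemma~\ref{l:decode}, the formula is satisfiable.

The error of the reduction is therefore at most $2\eta=2^{1-c_2k}=2^{-\Omega(\sqrt{\log n})}$. Since $N=n^{O(1)}$, this is at most $2^{-c\sqrt{\log N}}$ for some constant $c>0$.
\qed\end{proof}

\end{document}
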